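\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{lemmaagain}{Lemma \ref{elliptic}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
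\newcommand{\Spin}{\mathrm{Spin}}

\begin{document}

\title{Generic cusp forms and vanishing pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11F70; Secondary 11F67, 14M27, 22E55}

\begin{abstract}
Let $G$ be a connected semisimple group over a number field $k$, and $H$ a connected subgroup without rational characters. Following Ash, Ginzburg and Rallis, $(G,H)$ is a vanishing pair if every cusp form on $G$ has zero period over $H$. We determine all vanishing pairs for which $\h^\perp$ contains a regular element: they are those for which the centralizer of the generic point of $\h^\perp$ is an isotropic torus. For $G$ quasi-split and $H$ arbitrary, we prove that some generic cusp form has a nonzero period over $H$ if and only if this centralizer is an anisotropic torus. The subgroup $H$ need not be reductive or spherical.
\end{abstract}

\maketitle
\tableofcontents

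\section{Introduction}

Let $G$ be a connected semisimple algebraic group over a number field $k$ with ring of adeles $\A$. Throughout the paper, $H$ is a connected $k$-subgroup of $G$ with no nontrivial character defined over $k$. Then $[H]=H(k)\backslash H(\A)$ has finite volume \cite{Bo}. Cusp forms are bounded, so every cusp form $\varphi$ on $G$ has a period
$$\mathcal P_H(\varphi)=\int_{[H]}\varphi(h)\,dh .$$

The first thing to ask about this period is whether it is identically zero. Ash, Ginzburg and Rallis \cite{AGR} call $(G,H)$ a \emph{vanishing pair} when it is. They found several families of such pairs, among them $(\Sp_{2m+2n},\Sp_{2m}\times\Sp_{2n})$ and $(\SO_{4n+2},\SL_{2n+1})$. The pair $(\SL_{2n},\Sp_{2n})$ goes back to Jacquet and Rallis \cite{JR}, and its unitary form to Dijols and Prasad \cite{DP}. These results are inputs to the study of distinguished automorphic spectra, see \cite{LO,WX}; for a recent local result of the same kind see \cite{Mu}. They treat one family at a time. In the other direction, a distinguished supercuspidal representation gives a cusp form with nonzero period, by Prasad and Schulze-Pillot \cite{PSP}. For local existence results on symmetric spaces see \cite{MO,Ma}.

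The absence of a general criterion for vanishing pairs is pointed out in the introduction of Prasad's paper \cite{Pr}, which goes on to solve a different problem. It decides, by looking at the orbits of a maximal unipotent subgroup, when a symmetric space over a local field can carry a generic representation. In an appendix, Sakellaridis explains the answer by means of the moment map and a theorem of Knop: one orbit which supports a Whittaker functional constrains the \emph{generic} cotangent vector. Gourevitch and Sayag \cite{GS} extended this to other nilpotent orbits. These conditions are geometric and do not detect cuspidality. For instance $\SL_2\backslash\SL_3$ carries generic representations but no cusp forms.

In this paper we show that the generic cotangent vector also detects cuspidality, once its field of definition is taken into account. Let $\kappa$ be the Killing form of $\g$, and put
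$$E=\h^\perp\subset\g .$$
Let $\xi\in\g(k(E))$ be the generic point of the vector space $E$, and $G_\xi$ its centralizer, a group over the function field $k(E)$. We will compare it with the following property, which is easy to test in examples.

\begin{definition}[Property {$[S]$}]
The pair $(G,H)$ has property $[S]$ ($S$ for split) if there is a cocharacter $\lambda:\Gm\to G$, defined over $k$, such that
\begin{enumerate}
\item $\lambda(\Gm)$ normalizes $H$ and is not contained in $H$;
\item $d\lambda(1)\in\h+\bb$ for a Zariski dense set of Borel subalgebras $\bb$ of $\g_{\bar k}$.
\end{enumerate}
\end{definition}

In words, $H$ can be enlarged by a split torus without enlarging its generic orbits on the flag variety. The two main theorems of the paper are the following.

\begin{thm}\label{main1}
Suppose that $\h^\perp$ contains a regular element of $\g$. Then $G_\xi$ is a maximal torus, and the following are equivalent.
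\begin{enumerate}
\item $(G,H)$ is a vanishing pair.
\item The torus $G_\xi$ is isotropic over $k(E)$.
\item $(G,H)$ has property $[S]$.
\end{enumerate}
\end{thm}

\begin{thm}\label{main2}
Suppose that $G$ is quasi-split, and let $H$ be arbitrary. Let $U$ be the unipotent radical of a Borel $k$-subgroup, and $\psi_U$ any non-degenerate character of $[U]$. Then $\mathcal P_H$ is nonzero on some $\psi_U$-generic cuspidal representation of $G(\A)$ if and only if $G_\xi$ is a torus which is anisotropic over $k(E)$.
\end{thm}

Here ``generic'' means that the $\psi_U$-Fourier coefficient is nonzero on the representation.

\begin{remark}
The hypothesis of Theorem \ref{main1} holds if and only if $H$ meets some maximal unipotent subgroup of $G_{\bar k}$ trivially (Lemma \ref{regular}). By Benoist and Kobayashi \cite{BK}, it is also equivalent to the temperedness of $L^2(G(\C)/H(\C))$. Thus Theorem \ref{main1} solves the problem of vanishing pairs for tempered homogeneous spaces, and Theorem \ref{main2} solves it for generic cusp forms on all homogeneous spaces. For non-generic cusp forms on non-tempered spaces we prove only a sufficient condition for vanishing, Theorem \ref{vanishing}. It applies, for example, to $(E_6,F_4)$ and $(F_4,\Spin_9)$ with $H$ split.
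\end{remark}

The argument runs as follows. Section \ref{whittaker} is the argument of Prasad and Sakellaridis, and shows that a generic cusp form with nonzero period forces $\xi$ to be regular. In section \ref{sectvan} we use the same passage between the generic covector and individual orbits, with $\Gm$ in place of the additive group. A split cocharacter in the center of $G_\xi$ produces a combination of eigenvalues of $\xi$ which is a \emph{linear} function on $\h^\perp$. This function is a vector field on $H\backslash G$, tangent to every Borel orbit, and property $[S]$ follows. Along this vector field the period of a cusp form satisfies an ordinary differential equation with constant coefficients. It is also bounded and tends to zero in one direction, so it vanishes. The vector field and the differential equation are special cases of Knop's theory of central automorphisms and invariant differential operators \cite{Kn3,Kn4}; we give direct proofs.

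The converse is proved in section \ref{converse} by Poincar\'e series, as in \cite{PSP}. The local test functions are built from elliptic elements of the Lie algebra, a classical device for which see \cite{BP}. The difficulty is that a torus can be anisotropic over a number field and yet isotropic at every unramified place, as happens with biquadratic extensions. In section \ref{proofelliptic} we use the list of spherical roots to show that, one simple factor at a time, this does not happen to $G_\xi$. Section \ref{examples} gives examples, including the cuspidal counterpart of the main theorem of \cite{Pr}.

We close the introduction with the question that our results suggest. Theorem \ref{main1} answers it affirmatively when $\xi$ is regular.

\begin{question}
Is $(G,H)$ a vanishing pair exactly when $\xi$ lies in a proper parabolic subalgebra defined over $k(E)$?
\end{question}

\section{Generalities on the moment map}\label{generalities}

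We first reduce to $k=\Q$. Restriction of scalars does not change the periods, the Whittaker data, or property $[S]$. It replaces $G_\xi$ by a restriction of scalars of its base change to a purely transcendental extension of $k(E)$. This affects neither the regularity of $\xi$ nor the split rank of the center of $G_\xi$. \emph{From here until section \ref{examples} we take $k=\Q$.}

By Chevalley's theorem, $H$ is the stabilizer of a line $\Q v_0$ in a representation $V$ of $G$ over $\Q$. As $H$ has no rational characters, it is the stabilizer of the vector $v_0$, and it is unimodular. In particular $X=G/H$ is quasi-affine. The image of the moment map $T^*X\to\g^*\cong\g$ is $\Ad(G)E$.

Let $\mathbf T$ be the abstract Cartan torus of $G$, with roots $\Phi$, simple roots $S$ and Weyl group $W$. Put $Y=X_*(\mathbf T)\otimes\R$, and identify $Y$ with its dual by the Killing form $(\,,)$. The Galois group of $\Q$ acts on $Y$ through a finite group $\Delta$ of automorphisms of the Dynkin diagram. Let $\fa\subset Y$ be the span of the highest weights occurring in $\bar\Q[X]$, and $\fa_{\bar\Q}$ the corresponding subspace of a Cartan subalgebra. We use three known facts, all over $\bar \Q$. The first holds because $X$ is quasi-affine.

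\begin{enumerate}
\item[(F1)] (Knop, \cite[Satz 5.4]{Kn1} and \cite[\S3]{Kn2}.) The sets $\Ad(G)E$ and $\Ad(G)\fa_{\bar\Q}$ have the same closure. For $B$ in a dense open subset of the flag variety, the projection $\bb\to\mathrm{Lie}(\mathbf T)$ maps $E\cap\bb$ onto $\fa_{\bar\Q}$.
\end{enumerate}

So $\xi$ is semisimple, and $E$ contains a regular element if and only if $\fa$ does. Assume this for (F2) and (F3). Let $E^{rs}$ be the set of regular semisimple elements of $E$, and
$$\widetilde E=\{(\eta,B):\eta\in E^{rs}\cap\bb\}\longrightarrow E^{rs}.$$
This is geometrically a Galois covering with group $W$. Over generic $B$, the variety $\widetilde E$ is a nonempty open subset of a vector bundle. So exactly one geometric component $\widetilde E_0$ of $\widetilde E$ dominates the flag variety, and it is defined over $\Q$.

\begin{enumerate}
\item[(F2)] (Knop, \cite[\S3 and Theorem 7.4]{Kn2}.) The stabilizer of $\widetilde E_0$ in $W$ is the little Weyl group $W_X$. It preserves $\fa$ and acts on it as a reflection group. The spherical roots $\Sigma\subset\fa$ of $X$, which define the cone of central valuations, form a simple system for $W_X$.
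\item[(F3)] (Knop and Schalke, \cite[\S5]{KS}.) After scaling by positive numbers, each element of $\Sigma$ is a simple root, or a sum $\alpha+\beta$ of two distinct simple roots. If in the second case $\alpha$ and $\beta$ are orthogonal, then $\alpha^\vee$ and $\beta^\vee$ agree on $\fa$.
\end{enumerate}

To explain (F3): it is proved in \cite{KS} that every $G$-variety, spherical or not, determines a weak spherical datum. The set $S^p$ of this datum consists of simple roots orthogonal to $\fa$, so it is empty here. The weak spherical roots compatible with $S^p=\emptyset$ are those just listed, and the assertion on coroots is one of the axioms.

We also use the following results of Kostant \cite{Ko1,Ko2}. Let $B=TU$ be a Borel subgroup, and $f$ a sum of nonzero vectors in all the negative simple root spaces. Then $f+\bb$ consists of regular elements, it meets each regular adjoint orbit in a single free $U$-orbit, and the map $G\times(f+\bb)\to\g$ is smooth.

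\begin{lemma}\label{regular}
(a) Let a connected reductive group $M$ over $\bar\Q$ act on a variety, and let $F$ be a highest weight vector, of regular weight $\nu$, in its ring of regular functions. Then the maximal unipotent subgroup $U_M$ fixing $F$ acts freely on $\{F\ne0\}$.

(b) $E$ contains a regular element if and only if $\h\cap\uu=0$ for some maximal unipotent subgroup $U$ of $G_{\bar\Q}$.
\end{lemma}

\begin{proof}
(a) If $F(x)\neq0$, the linear form $y\mapsto (yF)(x)/F(x)$ on $\mathrm{Lie}(M)$ is fixed by the stabilizer of $x$ in $U_M$. It corresponds to an element of $\nu+\mathrm{Lie}(U_M)$, and $U_M$ acts freely on this set since $\nu$ is regular.

(b) If $\fa$ contains a regular element, some product of highest weight vectors in $\bar\Q[X]$ has regular weight, and (a) applies. Conversely, if $\h\cap\uu=0$, then $E+\bb=\g$. So $E$ meets $f+\bb$.
\end{proof}

Let $\eta$ be a regular semisimple element of $\g$ over a field $k'\supset\Q$. A Borel subalgebra containing $\eta$ identifies $X_*(G_\eta)\otimes\R$ with $Y$. The Galois group of $k'$ then acts through a subgroup $\Gamma_\eta$ of $W\rtimes\Delta$, well defined up to conjugacy. The torus $G_\eta$ is anisotropic if and only if $Y^{\Gamma_\eta}=0$.

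\begin{proposition}\label{galois}
If $\xi$ is regular, then $\Gamma_\xi$ is the group $\Gamma=W_X\rtimes\Delta$. Moreover $\Delta$ preserves $\fa$ and $\Sigma$.
\end{proposition}

\begin{proof}
Let $k_1/\Q$ be the extension with group $\Delta$. Then $\widetilde E_{k_1}\to E^{rs}$ is a Galois covering with group $W\rtimes\Delta$, and it describes the Galois action on the cocharacters of $G_\xi$. Since $\widetilde E_0$ is geometrically irreducible and defined over $\Q$, its base change to $k_1$ is a connected component, with stabilizer $W_X\rtimes\Delta$. By (F1) the image of $\widetilde E_0$ in $\mathrm{Lie}(\mathbf T)$ is dense in $\fa_{\bar\Q}$, so $\Delta$ preserves $\fa$. For $\delta\in\Delta$, both $\Sigma$ and $\delta\Sigma$ are simple systems for $W_X$ which are positive on the dominant chamber of $Y$. Hence they coincide.
\end{proof}

Finally we fix conventions on cusp forms. By a cusp form we mean a smooth vector in an irreducible subrepresentation of $L^2_{\rm cusp}([G])$. It has an infinitesimal character, and it tends to zero at infinity on $[G]$ together with all its derivatives. The space $L^2_{\rm cusp}([G])$ is a Hilbert sum of irreducible representations, and for $\phi\in C_c^\infty(G(\A))$ there is a constant $C_\phi$ with
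\begin{equation}\label{sup}
\sup|R(\phi)\varphi|\le C_\phi\|\varphi\|_2\qquad\text{for all }\varphi\in L^2_{\rm cusp}([G]).
\end{equation}
See \cite{Go} for these facts. Let $\psi$ be the standard character of $\A/\Q$. For $G$ quasi-split, every non-degenerate character of $[U]$ has the form
$$\psi_U(\exp y)=\psi(\kappa(f,y)),$$
with $f\in\g(\Q)$ as in Kostant's results above.

\section{Whittaker model}\label{whittaker}

The following proposition is due to Prasad and Sakellaridis \cite[\S3 and Appendix]{Pr}. We recall the argument in the form we need.

\begin{proposition}\label{necessary}
If $G$ is quasi-split and $\mathcal P_H$ is nonzero on a generic cuspidal representation $\pi$, then $\xi$ is regular.
\end{proposition}

\begin{proof}
Fix a prime $p$. The representation $\pi_p$ has a nonzero $H(\Q_p)$-invariant linear form, so its contragredient is a quotient of $C_c^\infty(H(\Q_p)\backslash G(\Q_p))$. This contragredient is generic, since $\pi_p$ is unitary and generic. By the localization theorem \cite[Theorem 6.9]{BZ}, some orbit of $U(\Q_p)$ supports a Whittaker functional. That is, for some conjugate $H'$ of $H$ under $G(\Q_p)$, the character $\psi_U$ is trivial on $(U\cap H')(\Q_p)$. Hence
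$$f\in(\uu\cap\h')^\perp=\bb+\h'^\perp .$$
So $\h'^\perp$ meets $f+\bb$, and therefore contains a regular element.
\end{proof}

\section{The vanishing theorem}\label{sectvan}

Nothing in this section requires $\xi$ to be regular, or $G$ to be quasi-split.

\begin{proposition}\label{split}
If the center of $G_\xi$ contains a nontrivial $\Q(E)$-split torus, then $(G,H)$ has property $[S]$.
\end{proposition}

\begin{proof}
Choose a nontrivial cocharacter of the center of $G_\xi$, defined over $\Q(E)$. It spreads out to a family $\lambda_\eta$, for $\eta$ in a dense open subset $E^\circ$ of $E$, where $\eta$ is semisimple and $\lambda_\eta$ is a nontrivial central cocharacter of $G_\eta$. Put $z_\eta=d\lambda_\eta(1)$.

The $z_\eta$ lie in a single geometric conjugacy class, since $E^\circ$ is irreducible and there are only countably many classes of cocharacters. Also $h^{-1}\lambda_{h\eta}h$ is a family of cocharacters of the center of $G_\eta$, indexed by an open subset of the connected group $H$. By the rigidity of tori it is constant. Thus $\eta\mapsto\lambda_\eta$ is $H$-equivariant.

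Let $\g_m(\eta)$ be the weight spaces of $\lambda_\eta$, and consider the $H$-invariant rational function
$$F(\eta)=\kappa(z_\eta,\eta)=\sum_m m\cdot \mathrm{tr}\big(\ad\,\eta\,|\,\g_m(\eta)\big).$$
It is a fixed integral linear combination of the eigenvalues of $\ad\,\eta$, taken in some order. Taking the product over all orders gives an equation
$$F^N+c_1F^{N-1}+\dots+c_N=0,$$
where $c_i$ is a homogeneous polynomial on $E$ of degree $i$ which vanishes on nilpotent elements. Since $\Q[E]$ is integrally closed, $F$ is a polynomial. The equation shows that its degree is at most one and that it vanishes on all nilpotent elements of $E$. In particular $F$ is linear.

The derivative of $z_\eta$ in any direction has the form $[y,z_\eta]$, and $\kappa([y,z_\eta],\eta)=\kappa(y,[z_\eta,\eta])=0$. Differentiating $F$ at $\eta$ therefore gives
\begin{equation}\label{linear}
F(\eta')=\kappa(z_\eta,\eta')\qquad\text{for all }\eta\in E^\circ,\ \eta'\in E .
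\end{equation}
Fix $\eta_0\in E^\circ(\Q)$, and put $\lambda=\lambda_{\eta_0}$, $z=z_{\eta_0}$. As $F$ is $H$-invariant, $\Ad(h)z-z\in E^\perp=\h$ for $h\in H$. Hence $[z,\h]\subset\h$, and $\lambda(\Gm)$ normalizes $H$. For every Borel subalgebra $\bb$, the space $(\h+\bb)^\perp=E\cap[\bb,\bb]$ consists of nilpotent elements. So $F$ vanishes on it, which says that $z\in\h+\bb$.

It remains to see that $z\notin\h$. Otherwise $F=0$, and \eqref{linear} gives $\lambda_\eta(\Gm)\subset H$ for every $\eta\in E^\circ$. Let $d>0$ be the dimension of $\bigoplus_{m>0}\g_m(\eta)$. The top exterior power of this space defines an $H$-equivariant rational map $E\dashrightarrow\mathbb P(\wedge^d\g)$ over $\Q$. Lift it to a polynomial map $s:E\to\wedge^d\g$ with coprime coordinates. Such a lift is unique up to a scalar, so $h^{-1}s(h\eta)=\chi(h)s(\eta)$ for a rational character $\chi$ of $H$. By our standing assumption, $\chi=1$. Now $\lambda_\eta(t)$ lies in $H$ and fixes $\eta$, so it fixes $s(\eta)$. But it multiplies $s(\eta)$ by a positive power of $t$. This is a contradiction.
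\end{proof}

\begin{lemma}\label{ode}
Let $\lambda$ be as in property $[S]$, and let $D$ be the vector field on $H\backslash G$ generated by $Hg\mapsto H\lambda(t)g$. There are $n\ge1$ and $u_1,\dots,u_n$ in the center of the enveloping algebra of $\g_\C$ such that
$$D^n+u_1D^{n-1}+\dots+u_n=0$$
as a differential operator on $H\backslash G$.
\end{lemma}

\begin{proof}
Fix a Borel subgroup $B$ over $\bar\Q$, and a point $g_0\in G(\C)$ which is generic over $\bar\Q$. The set of $g$ with $d\lambda(1)\in\h+\Ad(g)\bb$ is dense and constructible over $\bar \Q$, so it contains $g_0$. Write $d\lambda(1)\in\h_\C+\Ad(g_0)b$ with $b\in\bb_\C$.

The action of $\Gm$ commutes with that of $G$. So the highest weight vectors of weight $\nu$ in $\C[H\backslash G]$ are spanned by eigenvectors $F$ of $D$ defined over $\bar\Q$. For such an $F$ we have $F(g_0)\ne0$ and $(DF)(g_0)=\nu(b)F(g_0)$. Hence $D$ acts on the whole isotypic component of type $\nu$ by the scalar $\nu(b)$.

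The coefficients of the polynomial
$$\prod_{w\in W}\big(T-(w(\nu+\rho)-\rho)(b)\big)$$
are $W$-invariant polynomials in $\nu+\rho$. By Harish-Chandra's isomorphism they are the eigenvalues of central elements $u_i$ on the representation of highest weight $\nu$. The factor $w=1$ shows that the resulting operator annihilates $\C[H\backslash G]$. On a quasi-affine variety every jet is the jet of a global regular function, so the operator is zero.
\end{proof}

\begin{thm}\label{vanishing}
Suppose that $H$ contains a connected subgroup $H_1$ without rational characters such that $(G,H_1)$ has property $[S]$. Then $(G,H)$ is a vanishing pair.
\end{thm}

\begin{proof}
Assume first that $H_1=H$. Let $\varphi$ be a cusp form, and put
$$I(s)=\int_{[H]}\varphi\big(h\lambda(e^s)\big)\,dh,\qquad s\in\R,$$
with $\lambda(e^s)\in G(\R)$. This function is bounded. The function $g\mapsto\int_{[H]}\varphi(hg)\,dh$ on $H(\R)\backslash G(\R)$ is smooth, and each $u_i$ acts on it by a scalar. By Lemma \ref{ode}, $I$ satisfies a nontrivial linear differential equation with constant coefficients. Being bounded on $\R$, it is a finite sum of unitary exponentials. It therefore suffices to prove that $I(s)$ tends to zero in one direction.

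The space $V^H$ is stable under $\lambda(\Gm)$, and $v_0\in V^H$ is not fixed by $\lambda(\Gm)$. After replacing $\lambda$ by its inverse if necessary, we find a nonzero $v\in V^H(\Q)$ with $\lambda(t)v=t^mv$ and $m>0$. For all $h\in H(\A)$, the vector $(h\lambda(e^s))^{-1}v$ is the adelic vector $v_s$ with real component $e^{-ms}v$ and finite components $v$. As $s\to+\infty$, it converges to a vector with real component zero.

Let $\Omega\subset G(\A)$ be compact. The set $\Omega^{-1}(V(\Q)\smallsetminus\{0\})$ is closed in $V(\A)$ and contains no vector with real component zero. So it does not contain $v_s$ for large $s$. For such $s$, no point of $H(\A)\lambda(e^s)$ lies in $G(\Q)\Omega$. Since $\varphi$ tends to zero at infinity, $I(s)\to0$. Hence $I=0$, and $\mathcal P_H(\varphi)=0$.

Now let $H_1\subset H$. In $L^2([H])$, the closed convex hull of the right $H(\A)$-translates of $\varphi|_{[H]}$ has a unique element of least norm. It is invariant, so it is the constant $c=\mathcal P_H(\varphi)/\mathrm{vol}[H]$. Choose convex combinations $\varphi_j$ of translates converging to $c$ in $L^2$. Convolve them on the right with a fixed continuous, compactly supported probability density on $H(\A)$. The resulting functions are uniformly bounded and converge pointwise to $c$. Their integrals over $[H_1]$ vanish by the first part. Hence $c=0$.
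\end{proof}

\section{The converse}\label{converse}

In this section we assume that $G_\xi$ is an anisotropic torus. By Proposition \ref{galois}, this means that $\xi$ is regular and $Y^\Gamma=0$. We need the following lemma, whose proof is the subject of the next section.

\begin{lemma}\label{elliptic}
Suppose that $Y^\Gamma=0$. Let $Y_j$ be the span of an irreducible component $\Phi_j$ of $\Phi$. Then some element of $\Gamma$ preserves $Y_j$ and fixes no nonzero vector of $Y_j$.
\end{lemma}

We next specialize $\xi$ to a rational point.

\begin{lemma}\label{hilbert}
There is a regular semisimple $\eta\in E(\Q)$ with $\Gamma_\eta=\Gamma$. If $G$ is quasi-split, then after conjugating $(B,f)$ by an element of $G(\Q)$ we may also assume that $\eta\in f+\bb$ and $U\cap H=1$.
\end{lemma}

\begin{proof}
The first assertion is Hilbert's irreducibility theorem on the affine space $E$. For the second, let $G^{sc}$ be the simply connected cover of $G$, and put
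$$\mathcal Y=\{(g,\eta)\in G^{sc}\times E:\eta\in\Ad(g)(f+\bb)\}.$$
By Kostant's results, the projection $\mathcal Y\to E$ is smooth. Its geometric fiber over a regular semisimple point is a bundle over $U$ whose fiber is a maximal torus of $G^{sc}$, so it is irreducible.

Let $\mathcal Y^\circ$ be the open subset where $\h\cap\Ad(g)\uu=0$. This condition defines a nonempty open subset of $G^{sc}$, by Lemma \ref{regular}. Over that subset $E+\Ad(g)\bb=\g$, so $\mathcal Y^\circ$ is a bundle of affine spaces over it. The quasi-split group $G^{sc}$ is a rational variety, since the torus in its big cell is induced. Hence $\mathcal Y^\circ$ is rational.

The map $\mathcal Y^\circ\to E$ is smooth, hence dominant, and its generic fiber is geometrically irreducible. So $\Q(E)$ is algebraically closed in $\Q(\mathcal Y^\circ)$, and the Galois group of $G_\xi$ over $\Q(\mathcal Y^\circ)$ is still $\Gamma$. Hilbert's theorem now gives $(g,\eta)\in\mathcal Y^\circ(\Q)$ with $\eta$ regular semisimple and $\Gamma_\eta=\Gamma$. Conjugate $(B,f)$ by $g$.
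\end{proof}

Fix such an $\eta$. If $G$ is not quasi-split, put $U=1$ and $\psi_U=1$ in what follows. The orbit $Uv_0$ is closed in $V$, because $U$ is unipotent, and $U\cap H=1$. Therefore
\begin{equation}\label{immersion}
U\times H\longrightarrow G,\qquad (u,h)\mapsto u^{-1}h,
\end{equation}
is a closed immersion.

Choose integral models, and call a prime $p$ \emph{good} if the following hold over $\Z_p$.
\begin{enumerate}
\item $G$ is semisimple, $H$ and $U$ are smooth, and \eqref{immersion} is a closed immersion.
\item The form $\kappa$ is perfect, and $\eta$ is integral with regular semisimple reduction.
\item The exponential maps $p\,\g(\Z_p)$ bijectively onto $J_p=\ker(G(\Z_p)\to G(\mathbb F_p))$, and its inverse induces a homomorphism from $J_p$ to $p\,\g(\Z_p)/p^2\g(\Z_p)$.
\item $\psi_U$ is trivial on $U(\Z_p)$.
\end{enumerate}
Almost all primes are good.

Let $G_1,\dots,G_r$ be the $\Q$-simple factors of $G$. By Lemma \ref{elliptic} and Chebotarev's theorem, there are distinct good primes $p_1,\dots,p_r$ with the following property. The Frobenius at $p_i$, as an element of $\Gamma_\eta$, preserves some $Y_j$ belonging to $G_i$ and fixes no nonzero vector in it. Let $G_i'$ be the corresponding absolutely simple factor of $G_i$ over $\Q_{p_i}$.

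Put $a=(p_1\cdots p_r)^{-2}$. For $p\in\{p_1,\dots,p_r\}$ define a character of $J_p$ by
$$\theta_p(\exp y)=\psi_p\big(a\,\kappa(\eta,y)\big).$$
It is trivial on $J_p\cap H(\Q_p)$, since $\eta\in\h^\perp$. In the quasi-split case, replace $f$ by $af$ in the definition of $\psi_U$. Since $a$ is a square, the new character is conjugate to the old one under $(2\rho^\vee)(\Q^\times)\subset T(\Q)$, so the notion of genericity is unchanged. Now $\theta_p=\psi_U$ on $J_p\cap U(\Q_p)$, because $\eta-f\in\bb=\uu^\perp$.

\begin{lemma}\label{cuspidal}
Let $\varphi$ be a continuous function on $[G]$ which transforms on the right under $J_{p_i}$ by $\theta_{p_i}$, for every $i$. Then all constant terms of $\varphi$ along proper parabolic $\Q$-subgroups vanish.
\end{lemma}

\begin{proof}
Fix $i$, and write $p=p_i$ and $G'=G_i'$. We claim that $\theta_p$ is nontrivial on $J_p\cap N'(\Q_p)$ for the unipotent radical $N'$ of every proper parabolic $\Q_p$-subgroup $P'$ of $G'$.

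The group $P'$ extends to a parabolic subgroup scheme over $\Z_p$. If the claim fails, then $\kappa(\eta,\mathfrak n'(\Z_p))\subset p\Z_p$. So the component in $\g'$ of the reduction of $\eta$ lies in $\mathfrak p'(\mathbb F_p)$. This component is regular semisimple, so its centralizer is a maximal torus of $P'_{\mathbb F_p}$. The sum of the roots of this torus in $\mathfrak n'$ is then a nonzero vector of $Y_j$ fixed by Frobenius. This contradicts the choice of $p$, and proves the claim.

Let $P$ be a proper parabolic $\Q$-subgroup with unipotent radical $N$. It fails to contain some $G_i$, and then it contains none of the geometric simple factors of $G_i$. Given $g\in G(\A)$, apply the claim to $g_p^{-1}Pg_p\cap G_i'$. We get $n\in N(\Q_p)$ such that $j=g_p^{-1}ng_p$ lies in $J_p$ and $\theta_p(j)\ne1$. The constant term satisfies
$$\varphi_N(g)=\varphi_N(ng)=\varphi_N(gj)=\theta_p(j)\varphi_N(g),$$
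so it is zero.
\end{proof}

\begin{thm}\label{existence}
If $G_\xi$ is an anisotropic torus, then $\mathcal P_H$ is nonzero on some cuspidal representation. If $G$ is quasi-split, this representation can be chosen $\psi_U$-generic.
\end{thm}

\begin{proof}
Define $\phi=\prod_v\phi_v\in C_c^\infty(G(\A))$ as follows. For $p\in\{p_1,\dots,p_r\}$, let $\phi_p$ be $\theta_p$ extended by zero. For the other good primes, let $\phi_p$ be the characteristic function of $G(\Z_p)$. At the remaining places, including $\infty$, take $\phi_v\ge0$ with $\phi_v(1)>0$ and small support. Put
$$\varphi(g)=\int_{[U]}\sum_{\gamma\in G(\Q)}\phi(u^{-1}\gamma g)\,\psi_U(u)\,du .$$
This is a smooth function on $[G]$, and it has compact support because $[U]$ is compact. It is cuspidal by Lemma \ref{cuspidal}. Its period is
$$\mathcal P_H(\varphi)=\int_{[U]}\ \sum_{x\in G(\Q)/H(\Q)}\ \int_{H(\A)}\phi(u^{-1}xh)\,dh\ \psi_U(u)\,du .$$

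Let $\Omega\subset U(\A)$ be a compact set mapping onto $[U]$, and take $u\in\Omega$. A coset $x$ contributes only if $xv_0$ lies in the finite set $V(\Q)\cap\Omega\,\mathrm{supp}(\phi)\,v_0$. Keep the finite components of $\phi$ fixed and shrink the support of $\phi_\infty$. Eventually only those $x$ remain for which $xv_0\in U(\R)v_0$. Since $u\mapsto uv_0$ is a closed immersion over $\Q$, these $x$ lie in $U(\Q)H(\Q)$. Then
$$\mathcal P_H(\varphi)=\prod_v\int_{U(\Q_v)}\int_{H(\Q_v)}\phi_v(u^{-1}h)\,\psi_U(u)\,dh\,du .$$

We check that each factor is nonzero. At a good prime other than the $p_i$, the integrand is the characteristic function of $U(\Z_p)\times H(\Z_p)$. At $p=p_i$, we have $u^{-1}h\in J_p$ only if both $u$ and $h$ lie in $J_p$, and then the integrand is $\theta_p(u)^{-1}\theta_p(h)\psi_U(u)=1$. At the remaining places, \eqref{immersion} allows us to take the support of $\phi_v$ so small that $\mathrm{Re}\,\psi_U(u)>0$ whenever $u^{-1}h$ lies in it. Thus $\mathcal P_H(\varphi)\ne0$.

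As $\phi'$ runs through an approximate identity, $R(\phi')\varphi$ converges uniformly to $\varphi$. So we can fix $\phi'\in C_c^\infty(G(\A))$ with $\mathcal P_H(R(\phi')\varphi)\ne0$. Write $\varphi=\sum_\pi\varphi_\pi$ according to a decomposition of $L^2_{\rm cusp}([G])$ into irreducible representations. By \eqref{sup}, the series $\sum_\pi R(\phi')\varphi_\pi$ converges uniformly. Hence $\mathcal P_H(R(\phi')\varphi_\pi)\ne0$ for some $\pi$.

For this $\pi$ we have $\varphi_\pi\neq0$, so there is a smooth vector $\varphi'\in\pi$ with
$$0\ne\int_{[G]}\varphi\,\overline{\varphi'}
=\int_{G(\A)}\phi(g)\,\overline{\int_{[U]}\varphi'(ug)\,\psi_U(u)^{-1}\,du}\ dg .$$
In the quasi-split case this shows that $\pi$ is $\psi_U$-generic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The element $\xi$ is regular and, by (F1), semisimple. So $G_\xi$ is a maximal torus. Proposition \ref{split} gives $(2)\Rightarrow(3)$, Theorem \ref{vanishing} gives $(3)\Rightarrow(1)$, and Theorem \ref{existence} gives $(1)\Rightarrow(2)$.
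\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $\mathcal P_H$ is nonzero on a generic cuspidal representation, then $\xi$ is regular by Proposition \ref{necessary}, and $G_\xi$ is anisotropic by Theorem \ref{main1}. The converse is Theorem \ref{existence}.
\end{proof}

\section{Proof of Lemma \ref{elliptic}}\label{proofelliptic}

We keep the notation of section \ref{generalities}, with $\xi$ regular, and restate the lemma.

\begin{lemmaagain}
Suppose that $Y^\Gamma=0$. Let $Y_j$ be the span of an irreducible component $\Phi_j$ of $\Phi$. Then some element of $\Gamma$ preserves $Y_j$ and fixes no nonzero vector of $Y_j$.
\end{lemmaagain}

\begin{proof}
We first make the action of $W_X$ on all of $Y$ explicit, using the associated roots of \cite{KS}. For $\gamma\in\Sigma$, put $\widehat\gamma=\{\gamma\}$ if $\gamma$ is a root. Otherwise, by (F3), $\gamma=\alpha+\beta$ with $\alpha,\beta$ orthogonal simple roots, and we put $\widehat\gamma=\{\alpha,\beta\}$. In the second case, for $x\in\fa$,
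$$s_\alpha s_\beta(x)=x-\langle x,\alpha^\vee\rangle\gamma,\qquad
(x,\gamma)=\tfrac12\langle x,\alpha^\vee\rangle\big((\alpha,\alpha)+(\beta,\beta)\big).$$
So in both cases $s_{\widehat\gamma}=\prod_{\alpha\in\widehat\gamma}s_\alpha$ acts on $\fa$ as the reflection in $\gamma$, and
\begin{equation}\label{sign}
(x,\alpha)\text{ and }(x,\gamma)\text{ have the same sign, for }x\in\fa\text{ and }\alpha\in\widehat\gamma .
\end{equation}
An element of $W$ is determined by its value at a regular vector, and $\fa$ contains one. Hence the $s_{\widehat\gamma}$ belong to $W_X$ and generate it.

Let $\gamma\ne\gamma'$ be in $\Sigma$. Then $(\gamma,\gamma')\le0$, so \eqref{sign} gives $(\gamma',\alpha)\le0$ for $\alpha\in\widehat\gamma$. In particular $\widehat\gamma$ and $\widehat{\gamma'}$ are disjoint. Moreover, distinct elements of $\widehat\Sigma=\bigcup_\gamma\widehat\gamma$ have nonpositive inner product. Indeed, either one of them lies in $\Sigma$ and the inequality just proved applies, or both are simple roots. As $\widehat\Sigma$ consists of positive roots, it is linearly independent. It is a base of the root system $\widehat\Phi\subset\Phi$ which it generates, and $W_X\subset W(\widehat\Phi)$.

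Put $C=\widehat\Sigma^\perp\subset Y$. The element $c=\prod_{\gamma\in\Sigma}s_{\widehat\gamma}$ of $W_X$, in any order, is a product of the reflections in the linearly independent vectors of $\widehat\Sigma$. So its fixed space is exactly $C$. It follows that
\begin{equation}\label{fixed}
Y^{W_X}=C,\qquad Y^\Gamma=C^\Delta .
\end{equation}
Every root lies in a single irreducible component, so $C$ is the direct sum of the spaces $C_j=C\cap Y_j$. These are permuted by $\Delta$. If $\Delta_j$ is the stabilizer of $\Phi_j$ in $\Delta$, the hypothesis gives $C_j^{\Delta_j}=0$.

\medskip
\noindent\textbf{Case 1} ($C_j=0$). The element $c$ has the required property.

\medskip
\noindent\textbf{Case 2} ($C_j\ne0$, and $\Phi_j$ is not of type $A_{2n}$). We show that this case does not occur. Let $S_j=S\cap\Phi_j$, and choose signs $\epsilon:S_j\to\{\pm1\}$ which are opposite on adjacent vertices of the Dynkin diagram. The diagram has a vertex fixed by all its automorphisms, or else has no nontrivial automorphism. So $\epsilon$ is invariant under $\Delta_j$.

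Take $x\in C_j$ nonzero, and define $y\in Y_j$ by
$$(y,\alpha)=\epsilon(\alpha)\,|(x,\alpha)|,\qquad\alpha\in S_j .$$
By (F3), each element of $\widehat\Sigma\cap\Phi_j$ is a simple root or a sum of two adjacent simple roots. So $y$ is orthogonal to it, because $x$ is. Thus $y\in C_j$. For every $\delta\in\Delta_j$ and $\alpha\in S_j$ we have $\epsilon(\alpha)(\delta y,\alpha)\ge0$. Hence $\sum_{\delta\in\Delta_j}\delta y$ is a nonzero element of $C_j^{\Delta_j}$, a contradiction.

\medskip
\noindent\textbf{Case 3} ($C_j\ne0$, and $\Phi_j$ is of type $A_{2n}$). Let $w_0$ be the longest element of $W(\Phi_j)$. Since $C_j^{\Delta_j}=0$, some $\delta\in\Delta_j$ acts on $Y_j$ as the diagram involution $-w_0$, and it acts on $C_j$ as $-1$. So $w_0$ fixes $C_j$ pointwise, and therefore lies in the Weyl group of $\Phi_j\cap C_j^\perp$. In type $A$ a root subsystem contains all the roots in its span, so $\Phi_j\cap C_j^\perp=\widehat\Phi\cap\Phi_j$. As $w_0$ makes all positive roots of $\Phi_j$ negative, it is the longest element of $W(\widehat\Phi\cap\Phi_j)$.

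Let $w_X$ be the longest element of $W_X$ with respect to $\Sigma$. Choose $x\in\fa$ positive on $\Sigma$. Then $w_Xx$ is negative on $\Sigma$. By \eqref{sign}, $x$ is positive and $w_Xx$ is negative on $\widehat\Sigma$. So $w_X$ is the longest element of $W(\widehat\Phi)$, and it acts on $Y_j$ as $w_0$. The element $w_X\delta\in\Gamma$ therefore acts on $Y_j$ as $-1$.
\end{proof}

\section{Examples}\label{examples}

We return to an arbitrary number field $k$. The first application is the global cuspidal counterpart of the main theorem of \cite{Pr}. Recall that an involution $\theta$ of $G$ is quasi-split if it carries some Borel subgroup of $G_{\bar k}$ to an opposite one. Equivalently, the real form attached to $\theta$ is quasi-split.

\begin{corollary}
Let $G$ be quasi-split and absolutely almost simple, and $\theta\neq1$ an involution of $G$ over $k$. Let $K$ be the identity component of $G^\theta$, and $K^1=[K,K]$. Some generic cusp form has a nonzero period over $K^1$ if and only if
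\begin{enumerate}
\item $\theta$ is quasi-split, and
\item we are not in the case where $G$ is split of type $A_{2n}$ and $\theta$ is inner.
\end{enumerate}
\end{corollary}

\begin{proof}
All unipotent elements of $G^\theta$ lie in $K^1$. By Lemma \ref{regular} and \cite[Corollary 1]{Pr}, the generic point $\xi$ for $H=K^1$ is regular if and only if $\theta$ is quasi-split. Assume this. By Theorems \ref{main1} and \ref{main2}, it remains to decide when property $[S]$ holds.

It fails if $K^1=1$, since no nonzero vector lies in a dense set of Borel subalgebras. Otherwise the connected normalizer of $K^1$ is a proper $\theta$-stable reductive subgroup containing $K$, so it equals $K$. Now $K$ is spherical, and its center has dimension at most one. So $[S]$ holds if and only if $K/K^1\cong\Gm$ over $k$ and $K^1$ is spherical.

By Kr\"amer's list \cite{Kr}, the pairs with $K^1\ne K$ and $K^1$ spherical are, geometrically and up to isogeny,
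$$(\SL_{p+q},\SL_p\times\SL_q)\ \text{with } p\ne q,\qquad(\SO_{4n+2},\SL_{2n+1}),\qquad(E_6,\Spin_{10}).$$
The quasi-split ones are those of the first family with $|p-q|=1$. They come from the quasi-split inner involutions in type $A_{2n}$. There the two generators of the cocharacter group of the center of $K$ lie in different conjugacy classes, which the diagram involution exchanges. So the center is split exactly when $G$ is split.
\end{proof}

Here are some further consequences.

\begin{enumerate}
\item Let $G$ be quasi-split, and $H$ reductive and contained in no proper parabolic $k$-subgroup. The connected normalizer of $H$ is generated by $H$ and its connected centralizer, and the latter is anisotropic. So $[S]$ fails. Hence some generic cusp form has a nonzero period over $H$ if and only if $H$ meets a maximal unipotent subgroup of $G_{\bar k}$ trivially.

\item Let $H$ be spherical, not necessarily reductive. Then $\h+\bb=\g$ for generic $\bb$. So $(G,H)$ is a vanishing pair as soon as $N_G(H)/H$ contains a nontrivial split torus. This covers the split forms of the three families displayed above, and the pair $(\SL_{2n+1},\Sp_{2n})$. It also accounts for the parity condition in the example $(\SO_{2m},\SL_m)$ of \cite{AGR}, since $\SL_m$ is spherical in $\SO_{2m}$ for $m$ odd.

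\item Let $(G,H)$ be a $k$-form of one of the symmetric pairs below, with $H$ split. We show that it is a vanishing pair. The first row recovers the results of \cite{JR} and \cite{DP}.
$$
\begin{array}{c|c|c|c}
(G,H)&M&\h\text{ as an $M$-module contains}&\dim\mathcal O\\ \hline
(\SL_{2n},\Sp_{2n}),\ n\ge2&\SL_2^n&\text{the $n$ copies of }\mathfrak{sl}_2&2n\\
(E_6,F_4)&\Spin_8&28+8_v+8_s+8_c&16\\
(F_4,\Spin_9)&\Spin_7&21+7+8&12
\end{array}
$$
Here $M$ is the connected centralizer in $H$ of a maximal $\theta$-split torus, read off from the real forms $\SU^*(2n)$, $E_{6(-26)}$ and $F_{4(-20)}$. There is a Borel subgroup $B$ of $G_{\bar k}$ such that $BH$ is open and $B\cap H$ contains a Borel subgroup $B_M$ of $M$. The variety $\mathcal O\subset\h$ is the orbit of a highest root vector $e\in\h(k)$.

The orbit $\mathcal O$ spans $\h$. So the highest weights in the third column occur among functions on $\mathcal O$, and they span the weight space of $M$. By Lemma \ref{regular}(a), the generic stabilizer of $B_M$ on $\mathcal O$ meets the unipotent radical trivially. Its image in the torus is finite, since the weights span. In each row $\dim B_M=\dim\mathcal O$, so $B_M$ has an open orbit on $\mathcal O$.

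It follows that the connected stabilizer $H_1$ of $e$ in $H$ is spherical in $G$. It has no characters. It is normalized by the highest coroot of $H$, which is split and does not lie in $H_1$. So $(G,H_1)$ has property $[S]$, and Theorem \ref{vanishing} applies.
\end{enumerate}

In the last example $(G,H)$ itself does not have property $[S]$, since $H$ has finite index in its normalizer. So the regularity hypothesis in Theorem \ref{main1} cannot be dropped.

\section{Concluding remarks}

\begin{remark}
Let $G$ be absolutely almost simple, and $\xi$ regular. Then $(G,H)$ is a vanishing pair if and only if there is no finite place $v$ at which $G(k_v)$ has a supercuspidal representation distinguished by $H(k_v)$. One direction is the globalization theorem of \cite[Theorem 4.1]{PSP}. For the other, take the representation $\pi$ constructed in Theorem \ref{existence}, and the place $v$ of $k$ which corresponds to the factor $G_1'$. The representation $\pi_v$ is distinguished and contains a $\theta_{p_1}$-eigenvector. By the claim in the proof of Lemma \ref{cuspidal}, this vector and its translates vanish in every proper Jacquet module. So $\pi_v$ is supercuspidal.
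\end{remark}

\begin{remark}
By \eqref{fixed}, the criterion of Theorem \ref{main1} can be read from the spherical roots. The pair is a vanishing pair if and only if some nonzero Galois-invariant vector of $Y$ is orthogonal to $\widehat\Sigma$. The coroots of $\widehat\Sigma$ are those from which Knop and Schalke build the map from the dual group of $X$ to the dual group of $G$. The criterion therefore agrees with what the conjectures of Sakellaridis and Venkatesh \cite{SV} lead one to expect: generic cusp forms occur when the $L$-group of $X$ is contained in no proper Levi subgroup of the $L$-group of $G$. None of those conjectures is used above.
\end{remark}

\end{document}
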